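\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\uz}{\underline{z}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Tame and wild homoclinic loops:\\ a classification in every dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine exactly which homoclinic loops to a hyperbolic equilibrium can generate chaos. There is no restriction on the dimension or the spectrum, and no genericity assumption on the loop. An explicit condition on the eigenvalues and the flips separates two alternatives. If it holds, all nearby systems have zero entropy near the loop, and their periodic and homoclinic orbits there make at most two rounds. If it fails, arbitrarily small smooth perturbations create full horseshoes and homoclinic tangencies. In particular, a loop that can generate a triple-round orbit can generate chaos. Every loop with tangent invariant manifolds is wild, and so is every loop with flips at both ends, whatever the eigenvalues are.
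\end{abstract}

\section{Introduction}

Consider a smooth system
\begin{equation}\label{eq:ode}
\dot w=X(w),\qquad w\in\R^n,
\end{equation}
with an orbit $\Gamma$ homoclinic to a hyperbolic equilibrium. The first question about such a loop is whether it is \emph{tame}, so that all nearby systems have simple dynamics near it, or \emph{wild}. For generic loops the answer is due to Shilnikov and depends on the eigenvalue closest to the imaginary axis. If this eigenvalue is real, a single periodic orbit bifurcates \cite{Sh68}. If it is complex, there are horseshoes \cite{Sh70}, and homoclinic tangencies occur in nearby systems \cite{OS}.

When a loop is continued in parameters, the hypotheses of these theorems break down. The main possibilities are the following; see \cite{CK,SSTC,HS} for surveys.
\begin{itemize}
\item[(i)] The leading stable and unstable eigenvalues are in resonance \cite{CDF,Be84}.
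\item[(ii)] There are additional leading eigenvalues. This happens at the saddle to saddle-focus transition of Belyakov \cite{Be80}, and at the 3DL transition of Kalia, Kuznetsov and Meijer \cite{KKM}, where the leading stable eigenspace is three-dimensional.
\item[(iii)] There is an orbit flip or an inclination flip. Depending on the eigenvalues, one finds a single cycle, a homoclinic doubling, or chaos \cite{KKO,Sa,HKK,Na}.
\item[(iv)] The stable and unstable manifolds have an additional common tangent direction. Two loops then coexist nearby \cite{Va}, and such pairs are a known source of horseshoes, see \cite{HS}.
\end{itemize}
Each case has been analyzed under its own genericity conditions. Their failure produces further cases, such as resonant flips \cite{HKN,HKr} and two simultaneous inclination flips \cite{SZ}, and the list has no end. The distinction between tame and chaotic loops also underlies Fiedler's global continuation theory \cite{Fi}. For arbitrary loops, Turaev \cite{Tu} determined the dimension to which the problem can be reduced. This does not settle the question of chaos: a flip in $\R^3$ obstructs the reduction to a surface, but it may be tame. We are not aware of an earlier criterion that covers all loops.

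This paper gives such a criterion. Call the stable or the unstable side of the loop \emph{regular} if it has a single, real leading eigenvalue and no flip. To each side we attach a \emph{rate}, which is read off from the first two eigenvalues on that side. Our result, Theorem~\ref{th:main}, says the following.
\begin{enumerate}
\item Suppose that the loop is nondegenerate, and that either both sides are regular, or one side is regular and has the strictly smaller rate. Then no nearby system has positive entropy near the loop, or a periodic or homoclinic orbit there with more than two rounds.
\item In every other case, arbitrarily small perturbations have a full horseshoe, and others have a homoclinic tangency.
\end{enumerate}
Thus there is nothing between doubling and chaos. For the codimension two flips the criterion reduces to the familiar division into types A, B and C. The first statement needs no nonresonance conditions and allows several degeneracies at once. The second includes loops for which all nearby single-round loops of codimension one and two are tame.

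The paper is organized as follows. In Section~\ref{sec:eq} we formulate the criterion and derive equations for the orbits near the loop, following Shilnikov and Lin \cite{SSTC,Li,Sa}. Section~\ref{sec:tame} proves a monotonicity property of these equations in the tame case, without linearization or center manifolds. In Section~\ref{sec:wild} every remaining case is rescaled to one of two limit systems. The main theorem is stated in Section~\ref{sec:main}, and Section~\ref{sec:ex} applies it to the 3DL transition and other examples.

\section{Derivation of the bifurcation equations}\label{sec:eq}

\subsection{Assumptions and the criterion}

We assume only that $X$ is $C^\infty$, that $w=0$ is a hyperbolic equilibrium, and that $\Gamma=\{\gamma(t)\}$ is homoclinic to it. Put $\overline\Gamma=\Gamma\cup\{0\}$. Let
\[
0<\alpha_1\le\alpha_2\le\dots,\qquad 0<\beta_1\le\beta_2\le\dots
\]
be the absolute values of the real parts of the stable and the unstable eigenvalues, listed with multiplicity. We set $\alpha_2=\infty$ if $\dim W^s=1$, and $\beta_2=\infty$ if $\dim W^u=1$. We often write $\alpha=\alpha_1$ and $\beta=\beta_1$.

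The loop is \emph{nondegenerate} if the tangent spaces of $W^s$ and $W^u$ along $\Gamma$ meet only in the direction of the flow. Then the adjoint equation $\dot\psi=-DX(\gamma(t))^{\mathsf T}\psi$ has a nonzero bounded solution $\psi$, unique up to a factor. If $\alpha_1<\alpha_2$, we say that the stable side has
\begin{itemize}
\item an \emph{orbit flip} if $e^{\alpha t}\gamma(t)\to0$ as $t\to+\infty$;
\item an \emph{inclination flip} if $e^{\alpha t}\psi(-t)\to0$ as $t\to+\infty$.
\end{itemize}
The stable side is \emph{regular} if $\alpha_1<\alpha_2$ and it has neither flip. Its \emph{rate} is
\begin{equation}\label{eq:rate}
\rho_s=\begin{cases}
\alpha_1&\text{if it is regular},\\
\min(\alpha_2,2\alpha_1)&\text{if it has an inclination flip},\\
\alpha_2&\text{otherwise (including the case $\alpha_1=\alpha_2$)}.
\end{cases}
\end{equation}
Flips, regularity and the rate $\rho_u$ of the unstable side are defined by reversing time. The criterion for tameness is:
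\begin{itemize}
\item[\textbf{(T)}] The loop is nondegenerate. Either both sides are regular, or one side is regular and its rate is strictly smaller than the rate of the other side.
\end{itemize}

\subsection{The flow near the equilibrium}

Let $Y$ be $C^7$-close to $X$. We move its equilibrium to the origin and straighten the local invariant manifolds:
\begin{equation}\label{eq:loc}
\dot x=Ax+f(x,y),\quad \dot y=By+g(x,y),\qquad f(0,y)=0,\quad g(x,0)=0.
\end{equation}
Here $A$ is stable, $B$ is unstable, and $Df$, $Dg$ vanish at the origin. If $\alpha_1<\alpha_2$, we write $x=(x_1,\hat x)$ and $A=\operatorname{diag}(-\alpha,\hat A)$, and we can also achieve
\begin{equation}\label{eq:nf}
f_1(x,0)=0,\qquad \partial_{x_1}f(0,y)=0 .
\end{equation}
This is the Ovsyannikov--Shilnikov normal form \cite{OS,SSTC}. For the first identity, replace $x_1$ by $\lim_{t\to\infty}e^{\alpha t}x_1(t)$, computed along the orbit of $(x,0)$. For the second, let $y(t)$, $t\le0$, be the orbit of $(0,y)$, and take the bounded solution of the Volterra equation
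\[
e(t)=e_1+\int_{-\infty}^t e^{(A+\alpha)(t-t')}\,\partial_xf(0,y(t'))\,e(t')\,dt' .
\]
Then use $e(0)$ as the first basis vector of the $x$-space over $y$. If $\beta_1<\beta_2$, we normalize the $y$-equation in the same way. These changes and the straightening cost at most four derivatives. Thus $f$ and $g$ are bounded in $C^3$, uniformly in $Y$, and the coordinates depend continuously on $Y$.

We use the following facts about the Shilnikov boundary value problem, see \cite[Chapter~2]{SSTC} and \cite{De}. Fix positive $\alpha^-<\alpha$ and $\beta^-<\beta$, and let $r$ be small. For $T>0$ and $|\xi|,|\eta|\le r$, system \eqref{eq:loc} has a unique small solution with $x(0)=\xi$ and $y(T)=\eta$. It depends smoothly on the data and satisfies
\begin{equation}\label{eq:crude}
|x(t)|\le Cre^{-\alpha^-t},\qquad |y(t)|\le Cre^{-\beta^-(T-t)},
\end{equation}
with $C$ independent of $r$, $T$ and $Y$. Its first derivatives in $(\xi,\eta)$ obey the same bounds without the factor $r$. Put
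\[
u(T,\xi,\eta)=x(T),\qquad v(T,\xi,\eta)=y(0).
\]
Moving the initial point along the orbit shows that $\partial_Tu=\partial_\xi u\cdot\dot x(0)$.

We need an expansion of $u$ whose remainder improves when $\xi_1$ is small.

\begin{lemma}\label{lem:loc}
Let $\alpha<\kappa_1\le\kappa_2<\min(\alpha_2,\alpha+\beta)$ and $\kappa_1<2\alpha$. Put $\chi(t)=|\xi_1|e^{-\kappa_1t}+e^{-\kappa_2t}$. If $r$ is small, then uniformly in $Y$
\[
u=\xi_1e^{-\alpha T}e_1+O(\chi(T)),\quad
\partial_Tu=-\alpha\xi_1e^{-\alpha T}e_1+O(\chi(T)),\quad
\partial_{(\xi,\eta)}u=O(e^{-\alpha T}).
\]
The symmetric statement holds for $v$ if $\beta_1<\beta_2$.
\end{lemma}

\begin{proof}
By \eqref{eq:loc} and \eqref{eq:nf},
\begin{gather*}
|f_1|\le C|y|(x_1^2+|\hat x|),\qquad |\hat f|\le C(x_1^2+r|\hat x|),\qquad |\partial_yf|\le C(x_1^2+|\hat x|),\\
|\partial_{x_1}f_1|\le C|x||y|,\qquad |\partial_{\hat x}f_1|\le C|y|,\qquad
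|\partial_{x_1}\hat f|\le C|x|,\qquad |\partial_{\hat x}\hat f|\le Cr .
\end{gather*}
Choose $\alpha^-,\beta^-$ with $\alpha+\alpha^->\kappa_1$ and $\alpha+\beta^->\kappa_2$. The convolution of $\chi$ with $e^{-(\alpha+\beta^-)t}$, or with $\|e^{\hat At}\|$, is $O(\chi)$.

Let $\tilde x=x-\xi_1e^{-\alpha t}e_1$ and $\mathcal N=\max_{[0,T]}|\tilde x|/\chi$. By \eqref{eq:crude},
\[
x_1^2\le|x|\,(|\xi_1|e^{-\alpha t}+|\tilde x|)\le Cr(1+\mathcal N)\chi .
\]
Hence $|f_1|\le Cr(1+\mathcal N)e^{-\beta^-(T-t)}\chi$ and $|\hat f|\le Cr(1+\mathcal N)\chi$. Variation of constants gives $\mathcal N\le C+Cr\mathcal N$, so $\mathcal N\le C$ for small $r$. This proves the first formula, and also $x_1^2+|\hat x|\le C\chi$.

Now let $(\delta x,\delta y)$ be the derivative of the solution in a direction $(\delta\xi,\delta\eta)$ of norm at most one. Define $\chi'$ like $\chi$, with $|\xi_1|+|\delta\xi_1|$ in place of $|\xi_1|$. Let $\mathcal N'=\max|\delta x-\delta\xi_1e^{-\alpha t}e_1|/\chi'$. As before, $|x||\delta x_1|\le Cr(1+\mathcal N')\chi'$. Therefore
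\[
|Df_1\cdot(\delta x,\delta y)|\le C(1+r\mathcal N')e^{-\beta^-(T-t)}\chi',\qquad
|D\hat f\cdot(\delta x,\delta y)|\le C(1+r\mathcal N')\chi',
\]
and again $\mathcal N'\le C$. This gives the third formula. For the second, take $\delta\eta=0$ and $\delta\xi=\dot x(0)$, whose first component is $-\alpha\xi_1+O(e^{-\beta^-T})$.
\end{proof}

\subsection{Cross-sections and the global map}\label{sec:glob}

Let $S_{in}$ be a small piece of an affine hyperplane in the $x$-space that crosses $\Gamma\cap W^s_{loc}$ transversally. Define $S_{out}$ in the $y$-space in the same way. The cross-sections are
\[
\Sigma_{in}=\{(\xi,v):\xi\in S_{in},\ |v|\text{ small}\},\qquad
\Sigma_{out}=\{(u,\eta):\eta\in S_{out},\ |u|\text{ small}\}.
\]
The flow along $\Gamma$ defines a local diffeomorphism $\Pi:(u,\eta)\mapsto(\xi,v)$.

Nondegeneracy means exactly that the projection of the graph of $\Pi$ to the space $\R^n$ of the variables $(u,v)$ is an immersion. The graph has dimension $n-1$. It can therefore be written as
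\begin{equation}\label{eq:cross}
h(u,v)=0,\qquad \xi=\Xi(u,v),\qquad \eta=H(u,v).
\end{equation}
Here $h,\Xi,H$ are defined on a full neighborhood of $0\in\R^n$, with values in $\R$, $S_{in}$, $S_{out}$, and $Dh\ne0$. They can be chosen to be bounded in $C^2$ and to depend continuously on $Y$ in $C^1$. Put
\[
\xi^0=\Xi(0),\qquad\eta^0=H(0),\qquad \ell=\partial_uh(0),\qquad m=\partial_vh(0).
\]

For $Y=X$ we have $h(0)=0$, and the flips are read off as follows:
\begin{equation}\label{eq:flips}
\begin{array}{lcc}
&\text{orbit flip}&\text{inclination flip}\\
\text{stable side}&\xi^0_1=0&\ell_1=0\\
\text{unstable side}&\eta^0_1=0&m_1=0 .
\end{array}
\end{equation}
Indeed, on $W^s_{loc}$ we have $x_1(t)=\xi_1^0e^{-\alpha t}$ and $\hat x(t)=o(e^{-\alpha t})$. Next, $\psi$ annihilates the tangent spaces of $W^s$ and $W^u$, and its product with any solution of the variational equation is constant. So $(\ell,-m)$ is proportional to the pair of values of $\psi$ on $\Sigma_{out}$ and $\Sigma_{in}$. By \eqref{eq:nf}, $e^{-\alpha t}e_1$ solves the variational equation along $W^u_{loc}$. Thus the first component of $\psi$ there is a nonzero multiple of $\ell_1e^{\alpha t}$, while the others are $o(e^{\alpha t})$ as $t\to-\infty$.

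Conversely, a $C^\infty$-small change of the triple $(h,\Xi,H)$ defines a diffeomorphism close to $\Pi$. Near $\Gamma$ it is realized by a $C^\infty$-small change of the vector field in a flow box away from the equilibrium. We shall specify perturbations in this way.

\subsection{Equations for the orbits near the loop}

Let $U$ be a small neighborhood of $\overline\Gamma$. A \emph{round} of an orbit in $U$ is a passage from $\Sigma_{out}$ to $\Sigma_{in}$. Suppose that the orbit does not tend to the equilibrium in either direction of time. Its successive passages from $\Sigma_{in}$ to $\Sigma_{out}$ are described by data $(T_i,\xi_i,\eta_i)$, $i\in\Z$, with all $T_i$ large. Put $u_i=u(T_i,\xi_i,\eta_i)$ and $v_i=v(T_i,\xi_i,\eta_i)$. Then
\begin{gather}
\xi_{i+1}=\Xi(u_i,v_{i+1}),\qquad \eta_i=H(u_i,v_{i+1}),\label{eq:sub}\\
E_i:=h(u_i,v_{i+1})=0 .\label{eq:bif}
\end{gather}
Conversely, each solution is an orbit. We also allow $T_i=\infty$, with $u_i=v_i=0$. Then periodic orbits and homoclinic loops with $N$ rounds both give solutions of least period $N$.

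By \eqref{eq:crude}, for any sequence of large $T_i$ the system \eqref{eq:sub} is a contraction in the supremum norm. So the sequence $(T_i)$ determines $(\xi_i,\eta_i)$, and \eqref{eq:bif} becomes a system for $(T_i)$ alone. By uniqueness and compactness, the solution of \eqref{eq:sub} commutes with the shift of indices and is continuous in the product topology.

\section{Analysis of the tame case}\label{sec:tame}

In this section we assume (T). We let $Y$ range over a $C^7$-neighborhood $\cU$ of $X$. Constants $C$ do not depend on $Y$ or on the orbit, and $o(1)$ tends to zero uniformly as $U$ and $\cU$ shrink.

\subsection{Scales}

After a possible reversal of time, the unstable side is regular and $X$ satisfies one of
\[
\text{(a) }\ \alpha>\beta;\qquad
\text{(b) }\ \alpha\le\beta<\min(\alpha_2,2\alpha);\qquad
\text{(c) }\ 2\alpha\le\beta<\alpha_2\ \text{ and }\ \ell_1\ne0 .
\]
If both sides are regular, we choose the direction of time in which $\alpha\ge\beta$.

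For each $Y$ we rescale time so that $\beta=1$, and we rescale $h$ so that $m_1\eta^0_1=-1$. Put
\[
z=e^{-T},\qquad \nu=\alpha(Y),\qquad a=\ell_1\xi^0_1 .
\]
In cases (b) and (c) we fix exponents as in Lemma~\ref{lem:loc} with $\kappa_2>1$. In case (b) we also take $\kappa_1>1$. With $R=|\xi_1|z^{\kappa_1-\nu}+z^{\kappa_2-\nu}$, the lemma gives
\begin{equation}\label{eq:uv}
\begin{aligned}
u&=z^\nu(\xi_1e_1+O(R)),&\quad \partial_zu&=\nu z^{\nu-1}(\xi_1e_1+O(R)),&\quad \partial_{(\xi,\eta)}u&=O(z^\nu),\\
v&=z(\eta_1^0e_1+o(1)),& \partial_zv&=\eta_1^0e_1+o(1),& \partial_{(\xi,\eta)}v&=O(z).
\end{aligned}
\end{equation}
In case (a) we instead put $\nu=1$ and $\kappa_2=\alpha^->1$, and read $\xi_1$, $\xi_1^0$ and $a$ as zero. The first line of \eqref{eq:uv} then follows from \eqref{eq:crude}.

Formally, \eqref{eq:bif} is now the monotone map $z_{i+1}=h(0)+az_i^\nu$. The difficulty is that $a$ can be arbitrarily small compared with the neglected terms. We therefore compare $a$ with the size of the orbit under study.

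Fix a solution of \eqref{eq:sub}--\eqref{eq:bif} in $U$ with $Z=\sup z_i>0$. Note that $Z=o(1)$. Put
\[
D=\sup_i(|u_i|+|v_i|),\qquad K=|a|+Z^{1-\nu},\qquad \Lambda=1+|\xi_1^0|/K .
\]
We claim that, for $z\le Z$ and $\xi=\xi^0+O(D)$,
\begin{equation}\label{eq:scales}
D+R=o(K),\qquad \Lambda\,(Z^\nu+Z)=o(1).
\end{equation}
Since $\xi_i=\xi^0+O(D)$, formulas \eqref{eq:uv} give $D\le C(|\xi_1^0|Z^\nu+Z)$. The quantities $Z$ and $Z^{\kappa_2-\nu}$ are $o(Z^{1-\nu})$. This settles case (a). In the other cases $\kappa_1-\nu<\nu$, so the first claim reduces to $|\xi^0_1|Z^{\kappa_1-\nu}=o(K)$. In case (b) this holds because $\kappa_1>1$, and the second claim follows from $\Lambda\le1+CZ^{\nu-1}$ and $2\nu>\kappa_1>1$. In case (c) both claims follow from $|\xi_1^0|\le C|a|$.

\subsection{Comparing a solution with its shift}

Let $(z_i',\xi_i',\eta_i')$ be the same solution with shifted indices, and let $\Delta$ denote the difference between the two. Put $\uz_i=\min(z_i,z_i')$ and
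\begin{gather*}
p_i=K|\Delta(z_i^\nu)|,\qquad q_i=|\Delta z_i|,\qquad d_i=|\Delta u_i|+|\Delta v_{i+1}|,\\
\sigma_i=p_i+q_{i+1},\qquad P_i=\uz_i^{\,\nu}d_{i-1},\qquad Q_i=\uz_{i+1}d_{i+1}.
\end{gather*}
The terms $P_i$ and $Q_i$ measure the influence of the previous and the next round.

By \eqref{eq:sub}, $|\Delta\xi_{i+1}|+|\Delta\eta_i|\le Cd_i$. To compute $\Delta u_i$ and $\Delta v_i$, first change $(\xi,\eta)$ at $z=\uz_i$ and then change $z$. For any covector $\bar\ell=\ell+O(D)$, formulas \eqref{eq:uv} and \eqref{eq:scales} give
\begin{align*}
|\Delta u_i|&\le C(\Lambda p_i+P_i+Z^\nu d_i),\\
\bar\ell\,\Delta u_i&=a\,\Delta(z_i^\nu)+o(p_i)+O(P_i+Z^\nu d_i),\\
\Delta v_{i+1}&=(\eta_1^0e_1+o(1))\,\Delta z_{i+1}+O(Q_i+Zd_i).
\end{align*}
Adding the first and the last estimate, we get
\begin{equation}\label{eq:d}
d_i\le C\Lambda\,(\sigma_i+P_i+Q_i).
\end{equation}
Subtracting the two equations \eqref{eq:bif} gives $\bar\ell\,\Delta u_i+\bar m\,\Delta v_{i+1}=0$ with $(\bar\ell,\bar m)=(\ell,m)+O(D)$. We bound the term $(Z^\nu+Z)d_i$ by \eqref{eq:d} and \eqref{eq:scales}, and obtain
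\begin{equation}\label{eq:key}
|\Delta z_{i+1}-a\,\Delta(z_i^\nu)|\le o(\sigma_i)+C(P_i+Q_i).
\end{equation}

\subsection{Small slope}

Suppose that $|a|\le Z^{1-\nu}/10$. By \eqref{eq:bif}, \eqref{eq:uv} and \eqref{eq:scales},
\[
(1+o(1))\,z_{i+1}=h(0)+(a+o(K))\,z_i^\nu .
\]
Hence $|z_{i+1}-h(0)|\le(\frac1{10}+o(1))Z$ for all $i$, and so every $z_i$ lies in $[Z/2,Z]$. Since $\nu<2$, it follows that $|a\Delta(z_i^\nu)|\le\frac25q_i$ and $p_i\le Cq_i$.

Let $q_*=\sup q_i$. Taking suprema in \eqref{eq:d} and using \eqref{eq:scales}, we find $\sup d_i\le C\Lambda q_*$, and then $P_i+Q_i=o(q_*)$. Now \eqref{eq:key} gives $q_*\le(\frac25+o(1))q_*$, so $q_*=0$. The sequence $(z_i)$ equals each of its shifts and is therefore constant.

\subsection{Large slope}

Suppose now that $|a|>Z^{1-\nu}/10$. Then $|a|\le K\le11|a|\le C$, and \eqref{eq:key} implies
\begin{equation}\label{eq:sig}
\sigma_i\le C_0\bigl(\min(p_i,q_{i+1})+P_i+Q_i\bigr).
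\end{equation}
The number $|\Delta(z_i^\nu)|$ is comparable to $\max(z_i,z_i')^{\nu-1}q_i$. Hence $\uz_i^{\,\nu}q_i\le CZp_i/K\le CZ^\nu p_i$ and $\uz_ip_i\le CZ^\nu q_i$. By \eqref{eq:scales},
\begin{equation}\label{eq:dom}
\Lambda\uz_i^{\,\nu}q_i=o(p_i),\qquad \Lambda\uz_ip_i=o(q_i),\qquad \Lambda^2\uz_i^{\,1+\nu}=o(1).
\end{equation}

Fix a small constant $\tau<1/(2C_0)$. We claim that, for $U$ and $\cU$ small enough,
\begin{equation}\label{eq:cone}
\max(P_i,Q_i)\le\tau\sigma_i\qquad\text{for all }i.
\end{equation}
Assume first that $P_i\ge Q_i$ and $P_i>\tau\sigma_i$ for some $i$. Then $\uz_i>0$ and $d_{i-1}>0$, and by \eqref{eq:d}
\[
p_i\le\tau^{-1}\uz_i^{\,\nu}d_{i-1},\qquad d_i\le C\tau^{-1}\Lambda\uz_i^{\,\nu}d_{i-1}.
\]
Since $Q_{i-1}=\uz_id_i$, estimates \eqref{eq:dom} give $\Lambda(q_i+Q_{i-1})=o(d_{i-1})$. On the other hand, \eqref{eq:d} and \eqref{eq:sig} give $d_{i-1}\le C\Lambda(q_i+P_{i-1}+Q_{i-1})$. Therefore
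\[
d_{i-1}\le2C\Lambda P_{i-1},\qquad q_i+Q_{i-1}=o(P_{i-1}),\qquad \sigma_{i-1}\le2C_0P_{i-1}.
\]
So the index $i-1$ satisfies the same assumption. Moreover, $P_i\le2C\Lambda Z^\nu P_{i-1}\le P_{i-1}/2$. By induction $P_j\to\infty$ as $j\to-\infty$, which is impossible.

Assume next that $Q_i\ge P_i$ and $Q_i>\tau\sigma_i$. Then $q_{i+1}\le\tau^{-1}\uz_{i+1}d_{i+1}$ and $d_i\le C\tau^{-1}\Lambda\uz_{i+1}d_{i+1}$. By \eqref{eq:dom}, $\Lambda(p_{i+1}+P_{i+1})=o(d_{i+1})$. As before, it follows that
\[
d_{i+1}\le2C\Lambda Q_{i+1},\qquad p_{i+1}+P_{i+1}=o(Q_{i+1}),\qquad \sigma_{i+1}\le2C_0Q_{i+1}.
\]
The assumption passes to $i+1$, and $Q_{i+1}\ge2Q_i$. This is again impossible, which proves \eqref{eq:cone}.

For small $\tau$, estimates \eqref{eq:key} and \eqref{eq:cone} give
\[
|\Delta z_{i+1}-a\Delta(z_i^\nu)|\le\tfrac12\bigl(|\Delta z_{i+1}|+|a\Delta(z_i^\nu)|\bigr).
\]
Hence $\operatorname{sign}\Delta z_{i+1}=\operatorname{sign}a\cdot\operatorname{sign}\Delta z_i$. Taking the shift by two, we see that $z_{i+4}-z_{i+2}$ has the same sign as $z_{i+2}-z_i$.

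\subsection{Summarizing lemma for the tame case}

\begin{lemma}\label{lem:tame}
Assume {\rm(T)}. If $U$ and $\cU$ are small, then for every $Y\in\cU$ and every solution of \eqref{eq:sub}--\eqref{eq:bif} in $U$, each of the sequences $(T_{2i})$ and $(T_{2i+1})$ is monotone in $(0,\infty]$.
\end{lemma}

\section{Analysis of the wild case}\label{sec:wild}

We now show that every loop violating (T) has the following property.
\begin{itemize}
\item[\textbf{(W)}] For every neighborhood $U$ of $\overline\Gamma$, each $C^\infty$-neighborhood of $X$ contains
\begin{itemize}
\item a field with a hyperbolic invariant set in $U$ on which the first return map to $\Sigma_{in}$ is conjugate to the full shift on two symbols;
\item a field with a hyperbolic single-round periodic orbit that has a nontransverse homoclinic orbit in $U$.
\end{itemize}
\end{itemize}
This property passes to limits. It is therefore enough to prove it after arbitrarily small perturbations that preserve a single-round loop close to $\Gamma$.

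\subsection{Two limit systems}

Take $T$ large and put $T_i=T+t_i$, with all $t_i$ in a bounded interval $J$. After solving \eqref{eq:sub}, we obtain a smooth map $E:J^\Z\to\ell^\infty$. We call $\cE=E/\theta$ a \emph{reduced system}, where $\theta\ne0$ is a normalizing constant. It has two properties that we need.

First, subtracting a constant from $h$ does not affect \eqref{eq:sub}. So the solutions of $\cE_i(t)=M$, $i\in\Z$, are orbits of a field that differs from the given one by $O(|\theta M|)$.

Second, the bounded solutions of the variational equation of the return map along such an orbit correspond to the elements of $\ker D\cE$. This is because $(T_i,\xi_i,\eta_i)$ are smooth coordinates of the $i$-th point on $\Sigma_{in}$, and they range over a compact set.

Let $S$ be the shift, $(St)_i=t_{i+1}$. The next lemma combines continuation from an anti-integrable limit \cite{AA} with the usual rescaling to the quadratic map \cite{PT}.

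\begin{lemma}\label{lem:limit}
Let $\cE^k$ be reduced systems of fields $Y_k\to X$, with $T\to\infty$ and $\theta\to0$. Suppose that $\cE^k$ converges in $C^2$ to the map $t\mapsto(F(t_i))_i$. Then {\rm(W)} holds in each of the following cases:
\begin{itemize}
\item[\rm(i)] $F(t)=e^{-\rho t}\cos\omega t$ with $\rho,\omega>0$, and $J\supset[-3\pi/\omega,\pi/\omega]$;
\item[\rm(ii)] $J$ is a neighborhood of $0$, $F'(0)=0\ne F''(0)$, and there are constant sequences $t^k\to0$, numbers $\varepsilon_k\ne0$ and $j\in\{1,-1\}$ such that $\|D\cE^k(t^k)-\varepsilon_kS^j\|=o(\varepsilon_k)$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (ii) we have $\varepsilon_k\to0$. Put $t_i=t^k+2\varepsilon_k\tau_i/F''(0)$. By Taylor's formula,
\[
\cE^k_i(t)-\cE^k_i(t^k)=\frac{2\varepsilon_k^2}{F''(0)}\bigl(\tau_{i+j}+\tau_i^2+o(1)\bigr)
\]
in $C^2$ on bounded sets. Reversing the indices if necessary, we take $j=1$. In both cases we thus have equations $G^k_i(\tau)=M$ that describe orbits of fields close to $X$, where $G^k\to G$ in $C^2$ and
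\[
\text{(i) }\ G_i=F(\tau_i),\qquad\qquad\text{(ii) }\ G_i=\tau_{i+1}+\tau_i^2 .
\]

\emph{Horseshoe.} Take $M=0$ in case (i) and $M=6$ in case (ii). For every sequence of signs, the limit system has a solution
\[
\text{(i) }\ \tau_i=\pm\frac{\pi}{2\omega},\qquad\qquad\text{(ii) }\ \tau_i=\pm\sqrt{6-\tau_{i+1}},\quad\sqrt3\le|\tau_i|\le3 .
\]
At these solutions $DG$ is diagonally dominant and has a uniformly bounded inverse. For large $k$ they all continue, with the same signs, to locally unique solutions at which $DG^k$ is invertible. By uniqueness and continuity in the product topology, these solutions form a compact invariant set conjugate to the full shift. On this set no nonzero tangent vector has a bounded orbit under the derivative of the return map. A compact invariant set with this property is hyperbolic if the dynamics restricted to it is chain recurrent \cite{CFS}, as it is here.

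\emph{Tangency.} In case (i), let $t_c\in(-\pi/2\omega,0)$ be the local maximum of $F$, and let $M=F(t_c)$. The equation $F=M$ has a simple root $t_a\in(t_c-2\pi/\omega,\,t_c-\pi/\omega)$. Take the solution with $\tau_0=t_c$ and $\tau_i=t_a$ for $i\neq0$. In case (ii), take $M=2$ and
\[
\tau_0=0,\qquad\tau_1=2,\qquad\tau_i=-2\ \ (i\ge2),\qquad\tau_i=-\sqrt{2-\tau_{i+1}}\ \ (i<0).
\]
By diagonal dominance, the equations with $i\ne0$ locally determine $(\tau_i)_{i\ne0}$ as a function of $(\tau_0,M)$. The remaining equation is $\phi(\tau_0,M)=0$, where
\[
\text{(i) }\ \phi=F(\tau_0)-M,\qquad\qquad\text{(ii) }\ \phi=\tau_0^2+\tfrac12\bigl(1+\sqrt{1+4M}\bigr)-M .
\]
At the chosen point $\phi=\partial_{\tau_0}\phi=0$, while $\partial^2_{\tau_0}\phi\ne0$ and $\partial_M\phi\ne0$. The same reduction for $G^k$ gives functions $\phi^k\to\phi$ in $C^2$. So $\phi^k=\partial_{\tau_0}\phi^k=0$ has a nearby root. It defines a solution of $G^k=M$ with $\ker DG^k\ne0$.

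The constant solution $t_a$, respectively $-2$, continues to a hyperbolic single-round periodic orbit. Any limit of far shifts of our solution is uniformly close to this constant solution, and hence equal to it. So our solution is a homoclinic orbit. It is nontransverse, since its variational equation has a nonzero bounded solution.
\end{proof}

Suppose that, for arbitrarily small $\varepsilon\ne0$, there are reduced systems as in the lemma that converge to
\begin{equation}\label{eq:twostep}
F(t_i)+\varepsilon e^{-\beta t_{i+1}},\qquad F'(0)=0\ne F''(0).
\end{equation}
Then a diagonal sequence satisfies (ii) with $t^k=0$, $j=1$ and $\varepsilon_k=-\beta\varepsilon$. So (W) holds in this situation too.

\subsection{Preparing a nondegenerate loop}\label{sec:prep}

Let $\Gamma$ be nondegenerate and violate (T). We perturb the linear part at the equilibrium. This changes $(h,\Xi,H)$ slightly, and we restore $h(0)=0$ and the equalities \eqref{eq:flips} by another small change of the triple. In this way we achieve the following.
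\begin{itemize}
\item If one side is regular, the other has a strictly smaller rate. For this, shrink the eigenvalues of the other side slightly.
\item Each side is of one of four types: regular (R); with a single complex leading pair (C); with an orbit flip only (OF); with an inclination flip only (IF). A side with several leading eigenvalues is turned into type C, by splitting a multiple real eigenvalue into a complex pair if necessary. A side with both flips is turned into type IF. The rates change only slightly.
\item All eigenvalues are simple, and their real parts, one for each conjugate pair, are rationally independent.
\end{itemize}
The last condition excludes all resonances. By Sternberg's theorem \cite{St}, a $C^\infty$ field with a nonresonant equilibrium is locally $C^\infty$-conjugate to its linear part. We call the perturbed field $X$ again and work in linearizing coordinates, so that
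\[
u_i=e^{AT_i}\xi_i,\qquad v_i=e^{-BT_i}\eta_i .
\]
All further perturbations concern only the global map. We take $S_{in}\subset\{x_1=\text{const}\}$ if the stable side is IF, and $S_{in}$ parallel to $e_1$ if it is OF. We choose $S_{out}$ in the same way.

One interaction between the sides has to be taken into account. If a side is OF and the other is IF, we replace the rate of the OF side by the minimum of that rate and $\alpha+\beta$. Otherwise the rates are left as they are. By rational independence, the resulting numbers $\rho_s'$ and $\rho_u'$ differ. Reversing time if necessary, we have
\[
\rho:=\rho_s'<\rho_u',
\]
and the stable side is not regular. There are two cases.
\begin{itemize}
\item[] \emph{Case 1:} $\beta>\rho$. We remove any flip of the unstable side, which does not change $\rho$. This side is then R or C.
\item[] \emph{Case 2:} $\beta<\rho$. The unstable side is then OF or IF.
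\end{itemize}
Below, a coefficient is called \emph{generic} if it can be made nonzero by a small change of $(h,\Xi,H)$ that preserves the loop and the types. We assume that these finitely many changes have been made.

\subsection{Asymptotics of the bifurcation equations}

Put $s=e^{-T}$. We unfold a stable flip with a parameter $\lambda=O(s^{\rho-\alpha})$: for type IF we add $\lambda u_1$ to $h$, and for type OF we add $\lambda e_1$ to $\Xi$. In Case~2 we unfold the unstable flip in the same way with $\lambda'=O(s^{\rho-\beta})$. On a side without a flip the parameter is zero. Both parameters tend to zero with $s$. The symbols $\ell,m,\xi^0,\eta^0$ refer to $\lambda=\lambda'=0$.

In this subsection $|u|$, $|v|$ and all remainders are measured in the $C^2$ norm of maps $J^\Z\to\ell^\infty$. Differentiation in $t$ does not change the order of the exponentials. So we always have $u=O(s^\alpha)$ and $v=O(s^\beta)$, and on sides with a flip $\hat u=O(s^{\alpha_2})$ and $\hat v=O(s^{\beta_2})$. On sides of type OF, equations \eqref{eq:sub} give, respectively,
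\begin{equation}\label{eq:of}
\begin{aligned}
u_{i,1}&=e^{-\alpha T_i}\bigl(\lambda+\partial_v\Xi_1(0)v_i+O(|u|+|v|^2)\bigr),\\
v_{i,1}&=e^{-\beta T_i}\bigl(\lambda'+O(|u|+|v|)\bigr).
\end{aligned}
\end{equation}
If an OF side faces an IF side, then $\alpha+\beta\ge\rho$, with strict inequality when the OF side is the unstable one. It follows that
\[
u=O(s^\rho)\ \text{ unless the stable side is IF},\qquad v=O(s^\rho)\ \text{ unless the unstable side is IF}.
\]
Hence $|u||v|=o(s^\rho)$. For two IF sides this holds because $\rho\le2\alpha$ and $\rho<2\beta$. Since $h(0)=0$, we obtain
\[
E_i=h(u_i,0)+h(0,v_{i+1})+o(s^\rho).
\]

In Case~1 the second term is $o(s^\rho)$. In Case~2 it is $c_2\lambda'e^{-\beta T_{i+1}}+o(s^\rho)$. Here $c_2=\eta_1^0$ for type IF, where the remainder is $O(s^{\beta_2}+s^{2\beta})$. For type OF we have $c_2=m_1$, by \eqref{eq:of}.

The first term contains $c_1\lambda e^{-\alpha T_i}$, with $c_1=\xi_1^0$ for type IF and $c_1=\ell_1$ for type OF. Up to $o(s^\rho)$, the rest of it is given by the following table.
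\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{lll}
\text{stable side}&\rho&\text{term}\\ \hline
\text{C}&\alpha&\ell\,e^{AT_i}\xi^0\\
\text{OF or IF}&\alpha_2&\hat\ell\,e^{\hat AT_i}\hat\xi^0\\
\text{IF}&2\alpha&\tfrac12\partial_{u_1}^2h(0)\,(\xi_1^0)^2\,e^{-2\alpha T_i}\\
\text{OF}&\alpha+\beta\quad&\ell_1\,\partial_{v_1}\Xi_1(0)\,\eta_1^0\,e^{-(\alpha+\beta)T_i}
\end{array}
\]
In each row the coefficient of order $s^\rho$ is generic. Thus
\begin{equation}\label{eq:exp}
E_i=c\,e^{-\rho T_i}\cos(\omega T_i+\varphi)+c_1\lambda e^{-\alpha T_i}+c_2\lambda'e^{-\beta T_{i+1}}+o(s^\rho).
\end{equation}
Here $c\neq0$, and $c_1,c_2$ are nonzero whenever the corresponding flip is present. We have $\omega>0$ if $\rho$ is the rate of a complex pair, and $\omega=\varphi=0$ otherwise. We normalize by $\theta=cs^\rho$.

If $\omega>0$, take $\lambda=\lambda'=0$ and let $T\to\infty$ with $\omega T+\varphi\in2\pi\Z$. Then Lemma~\ref{lem:limit}(i) applies.

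If $\omega=0$, the stable side has a flip. We define $\lambda$ by $c_1\lambda=-(\rho/\alpha)cs^{\rho-\alpha}$. The first two terms of \eqref{eq:exp} then equal $\theta F(t_i)$, where
\[
F(t)=e^{-\rho t}-\frac\rho\alpha\,e^{-\alpha t},\qquad F'(0)=0,\qquad F''(0)=\rho(\rho-\alpha)\ne0 .
\]
In Case~2 we take $c_2\lambda'=\varepsilon cs^{\rho-\beta}$ and obtain the limit \eqref{eq:twostep}. So (W) holds. Only Case~1 with $\omega=0$ remains.

\subsection{The coupling between rounds in Case 1}

Here $\cE$ tends to $(F(t_i))_i$, and we have to find the largest coupling between different $t_i$. We have $u=O(s^\kappa)$, with $\kappa=\alpha$ for type IF and $\kappa=\alpha_2=\rho$ for type OF. Also $v=O(s^\beta)=o(s^\kappa)$.

Consider a constant sequence $t$, so that $u_i=u$ and $v_i=v$, and a variation with $\|\delta t\|\le1$. We have
\[
\delta u_i=Au\,\delta t_i+e^{AT_i}\delta\xi_i,\qquad\delta v_i=-Bv\,\delta t_i+e^{-BT_i}\delta\eta_i .
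\]
Differentiating \eqref{eq:sub} gives first $\delta\xi,\delta\eta=O(s^\kappa)$, and then
\[
\delta\xi_i=\partial_u\Xi(0)Au\,\delta t_{i-1}+o(s^\kappa),\qquad \delta v_i=-Bv\,\delta t_i+o(s^\beta).
\]
By the choice of $S_{in}$, the restriction of $e^{AT_i}$ to its tangent space is $O(s^{\alpha_2})$ for type IF and $O(s^\alpha)$ for type OF. In both cases it is $O(s^{\alpha+\alpha_2-\kappa})$. Therefore
\begin{equation}\label{eq:coupling}
\delta E_i=b_0\,\delta t_i+b_+\,\delta t_{i+1}+b_-\,\delta t_{i-1}+o(s^\beta+s^{\alpha+\alpha_2}),
\end{equation}
where
\[
b_0=\partial_uh(u,v)Au,\qquad b_+=-mBv=O(s^\beta),\qquad b_-=\ell\,e^{AT_i}\partial_u\Xi(0)Au=O(s^{\alpha+\alpha_2}).
\]
Both $\beta$ and $\alpha+\alpha_2$ exceed $\rho$. Hence $b_0/\theta\to F'(t)$, and $b_0$ vanishes at a constant sequence that tends to $0$ as $T\to\infty$. We evaluate $b_\pm$ there.

We have $b_+=-mBe^{-BT}\eta^0+o(s^\beta)$. For type IF,
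\[
b_-=-\alpha\xi^0_1s^\alpha\,\hat\ell\,e^{\hat AT}\partial_{u_1}\hat\Xi(0)+o(s^{\alpha+\alpha_2}).
\]
For type OF, the vector $s^{-\alpha_2}Au$ tends to a nonzero vector $\bar u\in\operatorname{span}(e_1,e_2)$. It lies in $\ker\ell$ because $b_0=0$, so its direction depends only on $\ell$. Then
\[
b_-=\ell_1s^{\alpha+\alpha_2}\,\partial_u\Xi_1(0)\bar u+o(s^{\alpha+\alpha_2}).
\]
All these leading coefficients are generic. Where a complex pair is involved, the leading term contains a factor $\cos(\omega'T+\varphi')$.

By rational independence $\beta\ne\alpha+\alpha_2$. Select the one of $b_\pm$ with the smaller exponent, and let $T\to\infty$ along a sequence on which its cosine factor, if present, equals one. This coefficient dominates all other terms of \eqref{eq:coupling}. So Lemma~\ref{lem:limit}(ii) applies, with $j=1$ if $\beta<\alpha+\alpha_2$ and $j=-1$ otherwise. This proves (W) for all nondegenerate loops that violate (T).

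\subsection{Degenerate loops}

Let $\Gamma$ be degenerate. After a small change of $\Pi$, the projection of its graph to $(u,v)$ has a kernel of dimension exactly one. Let $\zeta$ be a linear function of $\xi-\xi^0$ that does not vanish on this kernel. Then $(u,v,\zeta)$ immerses the graph in $\R^{n+1}$. So \eqref{eq:cross} is replaced by
\[
h^1(u,v,\zeta)=h^2(u,v,\zeta)=0,\qquad\xi=\Xi(u,v,\zeta),\qquad\eta=H(u,v,\zeta).
\]
The differentials of $h^1$ and $h^2$ are independent, and $h^j(0)=\partial_\zeta h^j(0)=0$. Small changes of these functions are again realized by vector fields. As in Section~\ref{sec:prep}, we make the eigenvalues simple with rationally independent real parts, restore $h^j(0)=\partial_\zeta h^j(0)=0$, and linearize. We choose the direction of time so that $\alpha<\beta$. If the leading stable eigenvalue is real, we pass to linear combinations of $h^1,h^2$ such that $\partial_{u_1}h^2(0)=0$.

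Add $\lambda\zeta$ to $h^1$, with small $\lambda\ne0$. The loop persists. Now $\zeta$ can be eliminated from $h^1=0$, so the loop is nondegenerate, with $Dh(0)=\partial_{(u,v)}h^2(0)$. Its stable side has a complex leading pair or an inclination flip. If these loops violate (T), they satisfy (W), and so does $\Gamma$. Otherwise both leading eigenvalues are real, and
\begin{equation}\label{eq:deg}
\alpha<\beta<\min(\alpha_2,2\alpha),\qquad b:=\partial_{v_1}h^2(0)\,\eta_1^0\ne0 .
\end{equation}

In that case we return to $\lambda=0$. After a small perturbation and a rescaling of $h^1$, we have
\[
\xi_1^0\ne0,\qquad\partial_{u_1}h^1(0)=1,\qquad c:=\tfrac12\partial_\zeta^2h^2(0)\ne0 .
\]
Fix $L>0$ and add $\xi_1^0(Ls^{\alpha-\beta/2}\zeta-s^\alpha)$ to $h^1$. This term tends to zero with $s$, since $\beta<2\alpha$. In the $i$-th round put $\zeta_i=s^{\beta/2}\bar\zeta_i$. For bounded $(t,\bar\zeta)$, solve the analogue of \eqref{eq:sub} by contraction. Then, in $C^2$,
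\begin{align*}
s^{-\alpha}h^1(u_i,v_{i+1},\zeta_i)&\to\xi_1^0\bigl(e^{-\alpha t_i}-1+L\bar\zeta_i\bigr),\\
s^{-\beta}h^2(u_i,v_{i+1},\zeta_i)&\to c\,\bar\zeta_i^{\,2}+b\,e^{-\beta t_{i+1}} .
\end{align*}
Indeed, $v$ and $\zeta^2$ are $O(s^\beta)=o(s^\alpha)$. The terms $\hat u$, $|u|^2$ and $|u||\zeta|$ have orders $s^{\alpha_2}$, $s^{2\alpha}$ and $s^{\alpha+\beta/2}$, and these are $o(s^\beta)$ by \eqref{eq:deg}.

We solve the equations $h^1=0$ for $\bar\zeta$ by the implicit function theorem. The equations $h^2=0$, divided by $\theta=cs^\beta/L^2$, then form a reduced system with the same properties as before. As $s\to0$ it converges to
\[
(1-e^{-\alpha t_i})^2+\frac{bL^2}{c}\,e^{-\beta t_{i+1}} .
\]
Since $L$ is arbitrarily small, this is the situation \eqref{eq:twostep}.

\subsection{Summarizing lemma for the wild case}

\begin{lemma}\label{lem:wild}
Every homoclinic loop that violates {\rm(T)} has property {\rm(W)}.
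\end{lemma}

\section{The classification for the original ODE}\label{sec:main}

\begin{theorem}\label{th:main}
Let $X$ be a $C^\infty$ vector field on $\R^n$, and let $\Gamma$ be any orbit homoclinic to a hyperbolic equilibrium.
\begin{itemize}
\item[\rm(i)] Suppose that {\rm(T)} holds: $\Gamma$ is nondegenerate, and either both sides are regular, or one side is regular and has a strictly smaller rate \eqref{eq:rate} than the other. Then there are a neighborhood $U$ of $\overline\Gamma$ and a $C^7$-neighborhood $\cU$ of $X$ such that, for every $Y\in\cU$:
\begin{itemize}
\item all periodic orbits and all homoclinic loops of the equilibrium in $U$ make at most two rounds;
\item an orbit in $U$ that does not tend to the equilibrium in either direction of time tends, in each direction, to one such periodic orbit or loop;
\item every compact invariant subset of $U$ has zero topological entropy.
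\end{itemize}
\item[\rm(ii)] Suppose that {\rm(T)} fails, and let $U$ be any neighborhood of $\overline\Gamma$. Then $X$ is a $C^\infty$-limit of fields with a hyperbolic suspended full two-shift in $U$, which contains periodic orbits with every number of rounds. It is also a $C^\infty$-limit of fields with a homoclinic tangency in $U$ to a hyperbolic single-round periodic orbit.
\end{itemize}
\end{theorem}

\begin{proof}
Part (ii) is Lemma~\ref{lem:wild}. For part (i) we use Lemma~\ref{lem:tame}. A periodic sequence $(T_i)$ with monotone even and odd subsequences has period one or two. Since $(T_i)$ determines the orbit, the first statement follows.

For an orbit as in the second statement, $T_{2i}$ and $T_{2i+1}$ converge in $(0,\infty]$ as $i\to\pm\infty$. By continuity in the product topology, each limit is a solution of \eqref{eq:sub}--\eqref{eq:bif} of period one or two. This is a periodic orbit or a homoclinic loop.

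It follows that the only recurrent orbits in $U$ are the equilibrium and periodic orbits. By the Poincar\'e recurrence theorem, every ergodic invariant measure is carried by one of them. The variational principle gives zero entropy.
\end{proof}

\begin{corollary}[Three rounds imply chaos]
Suppose that arbitrarily $C^7$-small perturbations of $X$ have, in arbitrarily small neighborhoods of $\overline\Gamma$, a periodic orbit or a homoclinic loop with at least three rounds. Then the conclusion of Theorem~\ref{th:main}{\rm(ii)} holds.
\end{corollary}

Newhouse's theorem \cite{Ne}, in its multidimensional form \cite{GTS,Ro}, states that a smooth system with a homoclinic tangency lies in the closure of a \emph{Newhouse domain}, that is, of an open set in which systems with homoclinic tangencies are dense. This gives one more consequence.

\begin{corollary}
A vector field with a homoclinic loop that violates {\rm(T)} lies in the closure of a Newhouse domain.
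\end{corollary}

\section{The 3DL transition and other examples}\label{sec:ex}

\emph{Saddle to saddle-focus transitions.} At a 3DL point, and at a Belyakov point with a double stable eigenvalue, we have $\alpha_1=\alpha_2$. The stable side is not regular, and $\rho_s=\alpha_1$. Let $\sigma_0=\beta_1-\alpha_1$ be the saddle quantity. In any dimension, such a loop is tame if and only if it is nondegenerate, its unstable side is regular, and $\sigma_0<0$.

If $\dim W^u=1$, as in \cite{KKM}, the first two conditions hold automatically. The loop is then wild exactly when $\sigma_0\ge0$, whatever its direction of approach to the equilibrium and however many leading stable eigenvalues there are. If $\dim W^u\ge2$, a flip on the unstable side makes the transition wild even for $\sigma_0<0$.

\emph{Flips on one side.} Let the unstable side be regular. An orbit flip alone is tame exactly when $\beta_1<\alpha_2$. An inclination flip, with or without an orbit flip, is tame exactly when $\beta_1<\min(\alpha_2,2\alpha_1)$. In particular, no system near a flip at the resonance $\alpha_1=\beta_1$ has a triple-round orbit near the loop. This is the transition between types A and B considered in \cite{HKr}.

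\emph{Flips on both sides.} Take a nondegenerate loop in $\R^4$ with eigenvalues $-3$, $-1$, $1.1$, $4$ and one flip on each side. If the unstable flip is removed, then $\rho_u=1.1<2\le\rho_s$. If the stable flip is removed, then $\rho_s=1<2.2\le\rho_u$. So every nearby single-round loop with at most one flip is tame. The original loop is nevertheless wild. Its chaos cannot be detected by applying the codimension two theory to the nearby single-round loops.

\section{Discussion}

We have shown that every homoclinic loop to a hyperbolic equilibrium belongs to one of two classes. Its unfolding either stops at double-round orbits, or contains horseshoes and homoclinic tangencies. To decide which, one needs only $\alpha_1,\alpha_2,\beta_1,\beta_2$, the nondegeneracy of the loop, and the four coefficients in \eqref{eq:flips}. The eigenvalues and the flips are already monitored in numerical continuation \cite{CK}. Nonlinear coefficients play no role, although quadratic terms are responsible for the threshold $2\alpha_1$.

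The discussion in \cite{KKM} asks whether smooth linearization and homoclinic center manifolds can be avoided. For the question of tameness they can. Part (i) of the theorem uses neither, and part (ii) linearizes only after an arbitrarily small perturbation. We have not tried to optimize the number of derivatives in part (i).

The theorem concerns all small perturbations. It does not say that a wild system is itself chaotic, nor that a prescribed family through it meets the chaotic region. It also gives no bound on the number of single- and double-round cycles in the tame case. It would be interesting to find the corresponding classification for nonhyperbolic equilibria, for heteroclinic cycles, and within the Hamiltonian and reversible classes.

\begin{thebibliography}{99}\small
\bibitem{AA} S.~Aubry and G.~Abramovici. Chaotic trajectories in the standard map. The concept of anti-integrability. \emph{Physica D} 43 (1990).
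\bibitem{Be80} L.A.~Belyakov. Bifurcation set in a system with homoclinic saddle curve. \emph{Math. Notes} 28 (1980).
\bibitem{Be84} L.A.~Belyakov. Bifurcation of systems with homoclinic curve of a saddle-focus with saddle quantity zero. \emph{Math. Notes} 36 (1984).
\bibitem{CK} A.R.~Champneys and Yu.A.~Kuznetsov. Numerical detection and continuation of codimension-two homoclinic bifurcations. \emph{Int. J. Bifurcation Chaos} 4 (1994).
\bibitem{CDF} S.-N.~Chow, B.~Deng and B.~Fiedler. Homoclinic bifurcation at resonant eigenvalues. \emph{J. Dynam. Differential Equations} 2 (1990).
\bibitem{CFS} R.C.~Churchill, J.~Franke and J.~Selgrade. A geometric criterion for hyperbolicity of flows. \emph{Proc. Amer. Math. Soc.} 62 (1977).
\bibitem{De} B.~Deng. The \v Sil'nikov problem, exponential expansion, strong $\lambda$-lemma, $C^1$-linearization, and homoclinic bifurcation. \emph{J. Differential Equations} 79 (1989).
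\bibitem{Fi} B.~Fiedler. Global pathfollowing of homoclinic orbits in two-parameter flows. In \emph{Pitman Res. Notes Math.} 352, 1996.
\bibitem{GTS} S.V.~Gonchenko, D.V.~Turaev and L.P.~Shilnikov. On the existence of Newhouse domains in a neighborhood of systems with a structurally unstable Poincar\'e homoclinic curve (the higher-dimensional case). \emph{Russian Acad. Sci. Dokl. Math.} 47 (1993).
\bibitem{HKK} A.J.~Homburg, H.~Kokubu and M.~Krupa. The cusp horseshoe and its bifurcations in the unfolding of an inclination-flip homoclinic orbit. \emph{Ergodic Theory Dynam. Systems} 14 (1994).
\bibitem{HKN} A.J.~Homburg, H.~Kokubu and V.~Naudot. Homoclinic-doubling cascades. \emph{Arch. Ration. Mech. Anal.} 160 (2001).
\bibitem{HKr} A.J.~Homburg and B.~Krauskopf. Resonant homoclinic flip bifurcations. \emph{J. Dynam. Differential Equations} 12 (2000).
\bibitem{HS} A.J.~Homburg and B.~Sandstede. Homoclinic and heteroclinic bifurcations in vector fields. In \emph{Handbook of Dynamical Systems}, Vol.~3, Elsevier, 2010.
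\bibitem{KKM} M.~Kalia, Yu.A.~Kuznetsov and H.G.E.~Meijer. Homoclinic saddle to saddle-focus transitions in 4D systems. arXiv:1712.03212.
\bibitem{KKO} M.~Kisaka, H.~Kokubu and H.~Oka. Bifurcations to $N$-homoclinic orbits and $N$-periodic orbits in vector fields. \emph{J. Dynam. Differential Equations} 5 (1993).
\bibitem{Li} X.-B.~Lin. Using Melnikov's method to solve Silnikov's problems. \emph{Proc. Roy. Soc. Edinburgh} 116A (1990).
\bibitem{Na} V.~Naudot. Strange attractor in the unfolding of an inclination-flip homoclinic orbit. \emph{Ergodic Theory Dynam. Systems} 16 (1996).
\bibitem{Ne} S.E.~Newhouse. The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms. \emph{Publ. Math. IH\'ES} 50 (1979).
\bibitem{OS} I.M.~Ovsyannikov and L.P.~Shilnikov. On systems with a saddle-focus homoclinic curve. \emph{Math. USSR Sbornik} 58 (1987); Systems with a homoclinic curve of multidimensional saddle-focus type, and spiral chaos, ibid. 73 (1992).
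\bibitem{PT} J.~Palis and F.~Takens. \emph{Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations}. Cambridge University Press, 1993.
\bibitem{Ro} N.~Romero. Persistence of homoclinic tangencies in higher dimensions. \emph{Ergodic Theory Dynam. Systems} 15 (1995).
\bibitem{Sa} B.~Sandstede. \emph{Verzweigungstheorie homokliner Verdopplungen}. PhD thesis, Universit\"at Stuttgart, 1993.
\bibitem{Sh68} L.P.~Shilnikov. On the generation of a periodic motion from trajectories doubly asymptotic to an equilibrium state of saddle type. \emph{Math. USSR Sbornik} 6 (1968).
\bibitem{Sh70} L.P.~Shilnikov. A contribution to the problem of the structure of an extended neighborhood of a rough equilibrium state of saddle-focus type. \emph{Math. USSR Sbornik} 10 (1970).
\bibitem{SSTC} L.P.~Shilnikov, A.L.~Shilnikov, D.V.~Turaev and L.O.~Chua. \emph{Methods of Qualitative Theory in Nonlinear Dynamics}, Parts I and II. World Scientific, 1998 and 2001.
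\bibitem{SZ} S.~Shui and D.~Zhu. Codimension 3 nonresonant bifurcations of homoclinic orbits with two inclination flips. \emph{Sci. China Ser. A} 48 (2005).
\bibitem{St} S.~Sternberg. On the structure of local homeomorphisms of Euclidean $n$-space, II. \emph{Amer. J. Math.} 80 (1958).
\bibitem{Tu} D.~Turaev. On dimension of non-local bifurcational problems. \emph{Int. J. Bifurcation Chaos} 6 (1996).
\bibitem{Va} A.~Vanderbauwhede. Bifurcation of degenerate homoclinics. \emph{Results Math.} 21 (1992).
\end{thebibliography}

\end{document}
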